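\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{a4wide}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\bH}{\mathbb{H}}
\newcommand{\bs}{\backslash}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\tors}{\mathrm{tors}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\cork}{\operatorname{cork}}
\newcommand{\hgt}{\operatorname{ht}}
\newcommand{\covol}{\operatorname{covol}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Map}{\operatorname{Map}}
\newcommand{\Res}{\operatorname{Res}}
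\newcommand{\Tot}{\operatorname{Tot}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\SO}{\operatorname{SO}}

\newtheorem{thrm}{Theorem}[section]
\newtheorem{prop}[thrm]{Proposition}
\newtheorem{lem}[thrm]{Lemma}
\newtheorem{cor}[thrm]{Corollary}
\theoremstyle{remark}
\newtheorem{bmrk}[thrm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Torsion outside the middle degree]{On the torsion in the cohomology of
arithmetic hyperbolic manifolds outside the middle degree}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We study the principal congruence subgroups of cocompact arithmetic subgroups
of $\SO^0(d,1)$ defined by quadratic forms, with coefficients in an arbitrary
arithmetic module. In every degree other than $(d+1)/2$ we show that the
torsion in the cohomology, multiplied by a suitable integer independent of the
level, has arbitrarily small exponential growth rate. Along cofinal towers this
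proves the vanishing predicted by Bergeron and Venkatesh for the torsion prime
to the level. It also gives the conjecture of M\"uller and Pfaff for hyperbolic
manifolds in the limit of large level.
\end{abstract}

\maketitle

\section{Introduction}

Let $\Gamma$ be a cocompact arithmetic group acting on a symmetric space of
dimension $d$. Let $M$ be an arithmetic $\Gamma$-module, that is, a
$\Gamma$-stable lattice in a rational representation of the ambient algebraic
group over $\Q$. Bergeron and Venkatesh \cite[Conjecture 1.3]{BV} conjectured
that along a decreasing sequence of congruence subgroups $\Gamma_k$ with trivial
intersection one has
\begin{equation}\label{BVconj}
\log|H^j(\Gamma_k,M)_{\tors}|=o([\Gamma:\Gamma_k]),
\end{equation}
unless the fundamental rank is one and $j=(d+1)/2$. In the excluded case they
predicted exponential growth, at a rate given by the $L^2$-torsion. For strongly
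acyclic $M$ they proved that the alternating sum over all degrees has the
predicted size. The parallel question, with $\Gamma$ fixed and the weight of $M$
growing, was treated by Marshall and M\"uller \cite{MaM} for hyperbolic
3-manifolds, and by M\"uller and Pfaff \cite{MP} for $\SO^0(p,q)$ and
$\mathrm{SL}_3(\R)$. The result of \cite{MP} again concerns the alternating sum.
It is conjectured there that only the degree $(d+1)/2$ contributes to the
leading term.

Analytic torsion does not separate the degrees, so both conjectures require
upper bounds of another origin. A bound $O([\Gamma:\Gamma_k])$ is elementary,
and in dimension three L\^e \cite{Le} obtained it with the expected constant for
$M=\Z$. For lattices of higher rank, \eqref{BVconj} with $M=\Z$ was proved in
low degrees for several classes of groups by Ab\'ert, Gelander and Nikolov
\cite{AGN}, by Ab\'ert, Bergeron, Fr\k{a}czyk and Gaboriau \cite{ABFG}, and by
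Slutsky \cite{Sl}. These methods do not apply to closed hyperbolic manifolds.
For the manifolds considered below, Chen \cite{Ch} recently proved that the mod
$p$ Betti numbers grow like the rational ones in the limit over all finite
covers. That limit involves non-congruence covers and gives no information on a
congruence tower.

In this paper we study \eqref{BVconj} for congruence covers of closed hyperbolic
manifolds, in every dimension and in every degree in which it is conjectured.
We show that it can only fail through torsion of bounded exponent.

Let $F\neq\Q$ be a totally real number field with ring of integers $\cO$, and
fix an embedding $F\subset\R$. Let $d\geq3$. Let $Q$ be a quadratic form on
$F^{d+1}$ of signature $(d,1)$ which is positive definite at the other real
places, and put $G=\SO_Q$. Let $\Gamma$ be a torsion free subgroup of finite
index in $G(\cO)$ which lies in $\SO^0(d,1)$. Then $X=\Gamma\bs\bH^d$ is a closed
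oriented manifold. If $d$ is even, every cocompact arithmetic subgroup of
$\SO^0(d,1)$ is commensurable, up to conjugacy, with such a group. Arithmetic
$\Gamma$-modules are taken with respect to $\Res_{F/\Q}G$. For a non-zero ideal
$\fn\subset\cO$ let
\[
\Gamma(\fn)=\{\gamma\in\Gamma\colon\gamma\equiv1\bmod\fn\}.
\]
Our main result is the following.

\begin{thrm}\label{Thrm1}
Let $M$ be any arithmetic $\Gamma$-module and let $j\neq(d+1)/2$. For every
$\varepsilon>0$ there is an integer $P\geq1$ such that
\[
\log\left|P\cdot H^j(\Gamma(\fn),M)_{\tors}\right|\leq
\varepsilon\,[\Gamma:\Gamma(\fn)]
\]
for all non-zero ideals $\fn\subset\cO$.
\end{thrm}

The trivial module is allowed, and for even $d$ there is no restriction on the
degree. For odd $d$ the statement is false in degree $(d+1)/2$, see Remark
\ref{sharp}.

Let $\fn_k$ be a sequence of ideals whose norms tend to infinity. Put
$\Gamma_k=\Gamma(\fn_k)$ and $N_k=[\Gamma:\Gamma_k]$. We call the sequence
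cofinal if every non-zero ideal divides $\fn_k$ for large $k$. An example is
$\fn_k=k!\,\cO$. We write $A[P]$ for the kernel of multiplication by $P$ on an
abelian group $A$.

\begin{cor}\label{Cor1}
Let $M$ be an arithmetic $\Gamma$-module and let $j\neq(d+1)/2$.
\begin{enumerate}
\item If $(\fn_k)$ is cofinal, then \eqref{BVconj} holds for the part of the
torsion which is prime to the norm of $\fn_k$.
\item For any sequence $(\fn_k)$, \eqref{BVconj} holds if and only if
$\dim_{\F_p}H^j(\Gamma_k,M)[p]=o(N_k)$ for each fixed prime $p$.
\end{enumerate}
\end{cor}

Thus for even $d$ the Bergeron--Venkatesh conjecture for these towers is
equivalent to L\"uck approximation modulo each prime. Next we determine how the
torsion depends on $M$. If $d$ is odd, we call $M$ strongly acyclic if no
irreducible constituent of the representation of $\SO^0(d,1)$ on $M\otimes\C$ is
fixed by the Cartan involution. Then all groups $H^j(\Gamma_k,M)$ are finite. Let
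$T^{(2)}_X(M)$ be the $L^2$-torsion, normalized as in \cite{MP}.

\begin{thrm}\label{Thrm2}
Let $(\fn_k)$ be cofinal and put
$\mu_{j,k}=N_k^{-1}\log|H^j(\Gamma_k,\Z)_{\tors}|$. These numbers are bounded by
a constant which depends only on $\Gamma$. For every arithmetic $\Gamma$-module
$M$ and every $j\neq(d+1)/2$ one has
\begin{equation}\label{offmid}
N_k^{-1}\log|H^j(\Gamma_k,M)_{\tors}|=\mu_{j,k}\rk M+o(1)
\end{equation}
as $k\to\infty$. If $d=2n+1$ and $M$ is strongly acyclic, then
\begin{equation}\label{mid}
N_k^{-1}\log|H^{n+1}(\Gamma_k,M)|=(-1)^n\log T_X^{(2)}(M)
+\rk M\sum_{j\neq n+1}(-1)^{n+j}\mu_{j,k}+o(1).
\end{equation}
\end{thrm}

Now let $d=2n+1$, let $F$ be Galois over $\Q$, and let $M_m$, $m\in\N$, be the
modules of \cite[Theorem 1.1]{MP}. They are strongly acyclic, and by
\cite[section 3]{MP} there is a constant $c_n>0$ such that
\begin{equation}\label{L2asymp}
(-1)^n\log T^{(2)}_X(M_m)=c_n\vol(X)\,m\rk M_m+O(\rk M_m).
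\end{equation}
Conjecture 1.2 of \cite{MP} asserts that
$\log|H^j(\Gamma,M_m)|/(\vol(X)\,m\rk M_m)$ tends to $c_n$ for $j=n+1$, and to
$0$ for all other $j$.

\begin{cor}\label{Cor2}
Let $(\fn_k)$ be cofinal. Then
\[
\lim_{m\to\infty}\ \limsup_{k\to\infty}\
\frac{\log|H^j(\Gamma_k,M_m)|}{\vol(\Gamma_k\bs\bH^d)\,m\rk M_m}=
\begin{cases}c_n,&j=n+1,\\0,&j\neq n+1,\end{cases}
\]
and the same holds with $\liminf$ in place of $\limsup$.
\end{cor}

Neither conjecture is settled in full. We do not show that the numbers
$\mu_{j,k}$, $j\neq(d+1)/2$, tend to zero, and we do not prove the conjecture of
\cite{MP} at a fixed level.

The proof of Theorem \ref{Thrm1} goes as follows. We embed the torsion in a
divisible group by means of a tautological cocycle. The coordinates of this
cocycle are functions on the finite group $\Gamma/\Gamma(\fn)$. A totally
geodesic hypersurface of $X$ defines a partition of this group. Below its middle
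degree the covers of the hypersurface have small Betti numbers. So, up to a
coboundary, the restriction of the cocycle to each block has height linear in
the size of the block. We call such functions thin. The main step is Proposition
\ref{distr}, which says that the groups of thin functions attached to different
partitions generate a distributive lattice. A \v{C}ech argument then produces a
cohomologous cocycle which is thin for $d+1$ independent hypersurfaces at once.
Most of its values have bounded order modulo a set of small size, and this gives
the integer $P$.

The passage to hypersurfaces is suggested by the automorphic Lefschetz
properties of Bergeron and Clozel \cite{BC} and by the induction on dimension of
Avramidi, Okun and Schreve \cite{AOS}. Proposition \ref{distr} is in the spirit
of the Loomis--Whitney inequality. Its proof adapts the random pinning argument
of information theory \cite{Mo} and the Efron--Stein decomposition \cite{ES}. The
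height is modelled on the canonical polygon of a lattice, see \cite{Gr}.

Section \ref{prelim} contains the facts on lattices and heights that we need.
Thin functions are studied in section \ref{secthin}. Theorem \ref{Thrm1} is
proved in section \ref{secarith}, and the remaining statements in section
\ref{sectower}.

\section{Preliminaries}\label{prelim}

By a lattice we mean a subgroup $R$ of $\Z^I$, where $I$ is a finite set. All
norms are Euclidean norms or the associated operator norms, unless stated
otherwise. Let $R_\R$ be the real span of $R$, let $\cork R=|I|-\rk R$, and let
$\covol R$ be the covolume of $R$ in $R_\R$, with $\covol0=1$. The square of
$\covol R$ is a positive integer, and $|(\Z^I/R)_{\tors}|\leq\covol R$. For two
lattices in $\Z^I$ one has
\begin{equation}\label{submod}
\covol(R+R')\,\covol(R\cap R')\leq\covol R\,\covol R',
\end{equation}
since the isomorphism $R/(R\cap R')\to(R+R')/R'$ does not increase the quotient
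seminorms. If $\xi\in R^*=\Hom(R,\Z)$ is primitive, then
\begin{equation}\label{kernel}
\covol(\ker\xi)=|\xi|\covol R,
\end{equation}
where $|\xi|$ is the norm of $\xi$ as a functional on $R_\R$. The first part of
the next lemma is due to Gabber, see \cite{So}.

\begin{lem}\label{gabber}
Let $B$ be an integer matrix with $t$ rows, whose rows and columns have
$\ell^1$-norm at most $C$, where $C\geq1$. The torsion subgroup of the cokernel
of $B$ has order at most $C^t$. Each of its elements is represented by a vector
whose entries have absolute value at most $C$.
\end{lem}
\begin{proof}
For the first assertion apply Hadamard's inequality to a maximal independent set
of columns. A torsion element is represented by a real combination of the
columns, and the coefficients can be reduced to $[0,1)$.
\end{proof}

Let $\Lambda=\bigoplus_{\N}(\Q\oplus\Q/\Z)$. This is a divisible group in which
every finitely generated abelian group embeds. A family is an element
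$z\in\Lambda^I$ with $I$ finite. We regard it also as a homomorphism
$\Z^I\to\Lambda$. The concatenation of two families is written $(z,w)$. Fix an
integer $N\geq3$ and define
\[
\hgt R=\log\covol R+\cork R\cdot\log N,\qquad
h(z)=\min_{R\subset\ker z}\hgt R .
\]
We call $h(z)$ the height of $z$ and put $h(z\mid w)=h(z,w)-h(w)$.

Let $L\subset\Z^I\oplus\Z^W$ be a lattice. Put $L_0=L\cap\Z^W$ and let
$R\subset\Z^I$ be the projection of $L$. The projection of $L$ orthogonally to
$L_0$ is the graph over $R$ of a linear map $\psi\colon R_\R\to\R^W$. Hence
\begin{equation}\label{three}
\hgt L=\hgt L_0+\hgt R+s(L),\qquad s(L):=\tfrac12\log\det(1+\psi^*\psi),
\end{equation}
and the three terms are non-negative.

\begin{lem}\label{height}
Let $z\in\Lambda^I$ and $w\in\Lambda^W$.
\begin{enumerate}
\item The function $J\mapsto h(z|_J)$ on the subsets of $I$ is increasing and
submodular.
\item If $\ker(z,w)$ contains $r$ vectors of norm at most $C$ whose projections
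to $\Z^I$ are independent, then $h(z\mid w)\leq r\log C+(|I|-r)\log N$.
\item For $a\geq0$, the set $\{z(u)\colon u\in\Z^I,\ |u|\leq N^a\}$ has at most
$e^{(a+1)h(z)}$ elements.
\end{enumerate}
\end{lem}
\begin{proof}
Monotonicity follows from \eqref{three} and submodularity from \eqref{submod}.
For (2), add the $r$ vectors to a lattice which realizes $h(w)$ and use
Hadamard's inequality.

For (3) let $R$ realize $h(z)$, and let $S$ be the image in $\Z^I/R$ of the
vectors of norm at most $N^a$. Let $t\leq\cork R$ be the dimension of the span
of $S$ in $\R^I/R_\R$. Choose $u_1,\dots,u_t\in S$ which span a parallelepiped of
maximal volume there. By Cramer's rule the coordinates of each element of $S$
with respect to the $u_i$ lie in $[-1,1]$. So $S$ maps to the torsion subgroup of
$(\Z^I/R)/\sum\Z u_i$ with fibres of size at most $3^t$. This subgroup has order
at most $N^{at}\covol R$. Since $N\geq3$, the bound follows.
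\end{proof}

We need a second relative notion, which is better suited to linear algebra. For
$a\geq0$ let $c_a(z;w)$ be the minimum of $\hgt R$ over all lattices
$R\subset\Z^I$ for which there is a homomorphism
\[
\phi\colon R\to\Z^W\quad\text{with}\quad\|\phi\|\leq N^a,\qquad z|_R=w\circ\phi .
\]
This number does not increase if $a$ is increased or $w$ is enlarged. It is zero
if $z$ is a subfamily of $w$, and it equals $h(z)$ if $w$ is empty.

\begin{lem}\label{cost}
\begin{enumerate}
\item For $t\leq N^2$ one has
$c_{a+1}((z_1,\dots,z_t);w)\leq\sum_ic_a(z_i;w)$.
\item One has $c_{a+a'}(z;y)\leq c_a(z;w)+(a+1)\,c_{a'}(w;y)$.
\item If $w=(w_1,\dots,w_t)$, then $z=z_1+\dots+z_t$ with $z_i\in\Lambda^I$ and
$c_a(z_i;w_i)\leq c_a(z;w)$.
\end{enumerate}
\end{lem}
\begin{proof}
For (1) take the direct sum of the lattices.

For (2) let $(R,\phi)$ and $(R',\phi')$ realize $c_a(z;w)$ and $c_{a'}(w;y)$. We
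use $R''=\phi^{-1}(R')$ and $\phi'\phi$. Let $\bar R'=R'_\R\cap\Z^W$, let
$\bar\phi$ be $\phi$ followed by the projection orthogonal to $R'$, and let
$t\leq\cork R'$ be the rank of $\bar\phi$. We have
$\covol(\bar\phi R)\covol\bar R'=\covol(\phi R+\bar R')\geq1$. Therefore
\[
\covol(\ker\bar\phi)\leq\frac{N^{at}\covol R}{\covol(\bar\phi R)}
\leq N^{at}\covol R\,\covol\bar R'.
\]
The index of $R''$ in $\ker\bar\phi$ is at most $[\bar R':R']$. Thus
$\covol R''\leq N^{at}\covol R\covol R'$ and $\cork R''=\cork R+t$, which gives
(2).

For (3) write $\phi=(\phi_1,\dots,\phi_t)$. Since $\Lambda$ is divisible,
$w_i\circ\phi_i$ extends to a homomorphism $z_i\colon\Z^I\to\Lambda$. Choose such
extensions for $i<t$ and put $z_t=z-\sum_{i<t}z_i$.
\end{proof}

The two relative notions are compared by the following proposition.

\begin{prop}\label{split}
If $|I|,|W|\leq N^2$, then $c_7(z;w)\leq9\,h(z\mid w)$.
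\end{prop}
\begin{proof}
Put $\eta=h(z\mid w)$ and let $L\subset\ker(z,w)$ realize $h(z,w)$. We shall
replace $L$ repeatedly by sublattices, and $L_0$, $R$, $\psi$ always refer to the
current $L$. Note that $\hgt L_0\geq h(w)$ at every stage. By rounding
coordinates one sees that every real functional on $R_\R$ is within distance
$N/2$ of $R^*$.

Suppose first that $L_0^*$ contains a primitive $\xi$ with $|\xi|<N^{-2}$. Extend
$\xi$ to $\xi_1\in L^*$, and also to a real functional $\xi_2$ on $L_\R$ of norm
$|\xi|$. Then $\xi_1-\xi_2$ factors through $R_\R$. After changing $\xi_1$ by an
element of $R^*$ we have $|\xi_1|\leq1+N/2\leq N$. Replace $L$ by $\ker\xi_1$. By
\eqref{kernel} this raises $\hgt L$ by at most $2\log N$ and lowers $\hgt L_0$ by
at least $\log N$. Initially $\hgt L_0\leq h(w)+\eta$, so there are at most
$\eta/\log N$ such steps. After them every non-zero vector of $L_0^*$ has norm at
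least $N^{-2}$, and $\hgt L\leq h(w)+3\eta$. By \eqref{three} we get
$s(L)\leq3\eta$.

Suppose next that $\|\psi\|>N^3$. For a functional $\xi$ on $R_\R$ let $|\xi|'$ be
the norm of its pull-back to $L_\R$, so that $|\xi|'\leq|\xi|$. The largest
singular value of $\psi$ provides a functional with $|\xi|=N^3$ and
$|\xi|'\leq1$. Round it to $R^*$ and divide by an integer to make it primitive.
This gives a primitive $\xi\in R^*$ with $|\xi|'\leq N$ and $|\xi|\geq N|\xi|'$.
Replace $L$ by $\ker\xi$. Then $L_0$ is unchanged. By \eqref{kernel}, applied to
$L$ and to $R$, the number $\hgt L$ rises by at most $2\log N$ and $s(L)$ drops by
at least $\log N$. After at most $3\eta/\log N$ such steps we have
$\|\psi\|\leq N^3$ and $\hgt L\leq h(w)+9\eta$. Thus $\hgt R\leq9\eta$.

The transference theorem \cite[Theorem 2.1]{Ba} states that, for a lattice of
rank $r$, the product of its last successive minimum and the first minimum of
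its dual is at most $r$. So $L_0$ contains $r=\rk L_0\leq N^2$ independent
vectors $\lambda_i$ of norm at most $N^4$. Choose a homomorphism
$\phi\colon R\to\Z^W$ whose graph lies in $L$. Then
$\phi=\psi+\sum_i\xi_i\otimes\lambda_i$ with real functionals $\xi_i$ on $R_\R$.
We may change each $\xi_i$ by an element of $R^*$, and so assume that
$|\xi_i|\leq N/2$. Then $\|\phi\|\leq N^3+N^7/2\leq N^7$ and
$z|_R=w\circ(-\phi)$.
\end{proof}

\section{Thin functions}\label{secthin}

Let $\Omega_k$, $k\in\N$, be finite sets with $|\Omega_k|\to\infty$. Heights of
objects with index $k$ are always formed with $N=|\Omega_k|$. By a partition
$\cP$ we mean a partition of each $\Omega_k$. The common refinement of $\cP$ and
$\cP'$ is written $\cP\vee\cP'$. Put
\[
\cM=\prod_{l,k\geq1}\Map(\Omega_k,\Lambda).
\]
The auxiliary index $l$ measures the size of an error that we allow. We usually
omit both indices, and inequalities are meant to hold for each $l$ and all $k$
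which are sufficiently large in terms of $l$.

We call $f\in\cM$ thin for $\cP$ if there are a number $a\geq0$, numbers
$\varepsilon_l\to0$ and $C_l\geq1$, and families $e=e_{l,k}$ such that
\begin{equation}\label{thin}
h(e)\leq\varepsilon_lN,\qquad\sum_{b\in\cP}c_a(f|_b;e)\leq C_lN.
\end{equation}
It is important that $a$ depends on neither $l$ nor $k$. Let $\cT_\cP$ be the set
of such $f$. For the partition into points we write $\cT_0$. Finitely many thin
elements can be served by the same $a$, $\varepsilon_l$, $C_l$ and $e$, because
$h(e,e')\leq h(e)+h(e')$. If $J$ is a union of blocks of $\cP$, then Lemma
\ref{cost}(1),(2) gives
\begin{equation}\label{reveal}
h(f|_J)\leq\sum_{b\subset J}c_a(f|_b;e)+(a+2)h(e).
\end{equation}

\begin{lem}\label{basic}
\begin{enumerate}
\item Let $f_1,\dots,f_t\in\cT_\cP$ and $g\in\cM$. Assume that there are $a$ and
$C_l$ with $\sum_{b\in\cP}c_a(g|_b;(f_1|_b,\dots,f_t|_b))\leq C_lN$. Then
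$g\in\cT_\cP$. In particular $\cT_\cP$ is a subgroup of $\cM$.
\item If $\cP'$ refines $\cP$, then $\cT_{\cP'}\subset\cT_\cP$.
\item If the blocks of $\cP$ have bounded size, then $\cT_\cP=\cT_0$.
\end{enumerate}
\end{lem}
\begin{proof}
The first two assertions follow from Lemma \ref{cost}(1),(2). For the third note
that $c_a(f(\omega);e)\leq c_a(f|_b;e)$ for $\omega\in b$.
\end{proof}

\begin{prop}\label{distr}
For any partitions $\cP_0,\cP_1,\dots,\cP_s$, $s\geq1$, one has
\[
\cT_{\cP_0}\cap\sum_{i=1}^s\cT_{\cP_i}=\sum_{i=1}^s\cT_{\cP_0\vee\cP_i}.
\]
\end{prop}
\begin{proof}
The right side is contained in the left by Lemma \ref{basic}. Conversely, let
$f=f_0=f_1+\dots+f_s$ with $f_i\in\cT_{\cP_i}$ for $0\leq i\leq s$, and choose
common data in \eqref{thin}. By \eqref{reveal} we have $h(f)=O_l(N)$. For
$S,S'\subset\Omega$ we abbreviate $h(f|_{S\cup S'})-h(f|_{S'})$ to $h(S\mid S')$.
By Lemma \ref{height}(1) this is increasing in $S$ and decreasing in $S'$.

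Put $\delta=1/(lC_l)$. For $0\leq i\leq s$ select each block of $\cP_i$ with
probability $\delta$, all choices being independent. Let $J_i$ be the union of
the selected blocks and let $J=\bigcap_{i=0}^sJ_i$. Put
$e'=(f_0|_{J_0},\dots,f_s|_{J_s})$. By \eqref{reveal},
\begin{equation}\label{exp1}
\E\,h(e')\leq(s+1)\left(1/l+(a+2)\varepsilon_l\right)N.
\end{equation}

For $A\subset\{1,\dots,s\}$ put $\cP_A=\cP_0\vee\bigvee_{i\in A}\cP_i$ and
$A^c=\{1,\dots,s\}\setminus A$. A block of $\cP_A$ has the form
$b=b_0\cap\bigcap_{i\in A}b_i$ with $b_i\in\cP_i$. Define
\[
S_A(b)=J_0\cup\Bigl(b_0\cap\bigcap_{i\in A}(J_i\cup b_i)\cap
\bigcap_{i\in A^c}J_i\Bigr).
\]
For $A'\subset A$ we write $S_{A'}(b)$ for the set attached to the block of
$\cP_{A'}$ which contains $b$. It is a subset of $S_A(b)$. For $A\neq\emptyset$
put
\[
S'_A(b)=\bigcup_{i\in A}S_{A\setminus\{i\}}(b),\qquad
\iota_A(b)=h\left(S_A(b)\mid S'_A(b)\right).
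\]

We first bound the numbers $\iota_A(b)$. Let $J^b$ be the set obtained in place
of $J$ when $b_0$ and the $b_i$, $i\in A$, are added to the selected blocks. Then
$S_A(b)=J_0\cup J^b$. A point of $S_A(b)\setminus b$ lies either in $J_0$, or in
$b_0$ and in $J_i$ for some $i\in A$. In both cases it belongs to $S'_A(b)$. Hence
\[
S_A(b)\setminus S'_A(b)\subset J^b\cap b,\qquad J^b\setminus b\subset S'_A(b),
\]
and so $\iota_A(b)\leq h(J^b\cap b\mid J^b\setminus b)$. The law of $J^b$ is that
of $J$ conditioned on an event of probability $\delta^{|A|+1}$. By submodularity,
$\sum_{b\in\cP_A}h(J\cap b\mid J\setminus b)\leq h(f|_J)\leq h(f)$. It follows
that
\begin{equation}\label{exp2}
\E\sum_{b\in\cP_A}\iota_A(b)\leq\delta^{-s-1}h(f)=O_l(N).
\end{equation}
By Markov's inequality we can fix a selection for which $h(e')$ and
$\sum_{A\neq\emptyset}\sum_b\iota_A(b)$ are at most three times their
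expectations. Then $e'$ satisfies the first condition in \eqref{thin}.

Say that $g\in\cM$ is of type $A$ if
\[
\sum_{b\in\cP_A}c_{a'}\left(g|_b;f|_{S_A(b)}\right)=O_l(N)
\]
for some $a'$ independent of $l$ and $k$. For $A=\{1,\dots,s\}$ we have
$b\subset S_A(b)$, so $f$ is of this type. It is therefore enough to show, by
induction on $|A|\geq1$, that every $g$ of type $A$ lies in
$\sum_{i\in A}\cT_{\cP_0\vee\cP_i}$.

By Proposition \ref{split} and Lemma \ref{cost}(1) we have
$c_8(f|_{S_A(b)};f|_{S'_A(b)})\leq9\iota_A(b)$. So Lemma \ref{cost}(2) and
\eqref{exp2} give
\begin{equation}\label{lower}
\sum_{b\in\cP_A}c_{a'+8}\left(g|_b;
\bigl(f|_{S_{A\setminus\{i\}}(b)}\bigr)_{i\in A}\right)=O_l(N).
\end{equation}
Let $A=\{i\}$. The set $S_\emptyset(b)$ is contained in
$J_0\cup(J_1\cap\dots\cap J_s)$. There each value of $f$ is an entry of $e'$ or a
sum of $s$ entries of $e'$. Hence $c_1(f|_{S_\emptyset(b)};e')=0$, and
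\eqref{lower} and Lemma \ref{cost}(2) show that $g\in\cT_{\cP_0\vee\cP_i}$.

Let $|A|\geq2$. Apply Lemma \ref{cost}(3) to each term of \eqref{lower}. This
gives $g=\sum_{i\in A}g_i$ with
\[
\sum_{b\in\cP_A}c_{a'+8}\left(g_i|_b;f|_{S_{A\setminus\{i\}}(b)}\right)=O_l(N).
\]
The set $S_{A\setminus\{i\}}(b)$ depends only on the block of
$\cP_{A\setminus\{i\}}$ which contains $b$. By Lemma \ref{cost}(1), $g_i$ is of
type $A\setminus\{i\}$. This completes the induction.
\end{proof}

\begin{cor}\label{cech}
Let $\cP_1,\dots,\cP_t$ be partitions with common refinement $\cP$. For
$A\subset\{1,\dots,t\}$ put $\cM_A=\cM/\sum_{i\in A}\cT_{\cP_i}$. Then the
alternating \v{C}ech complex
\[
0\to\cM/\cT_\cP\to\bigoplus_{|A|=1}\cM_A\to\bigoplus_{|A|=2}\cM_A\to\cdots
\]
is exact.
\end{cor}
\begin{proof}
By Proposition \ref{distr} with $s=1$ we have
$\cT_\cP\cap\cT_{\cP'}=\cT_{\cP\vee\cP'}$ for any two partitions. Let
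$T_1,\dots,T_r$ and $T'_1,\dots,T'_{r'}$ be groups of thin functions. We claim
that
\[
\Bigl(\sum_iT_i\Bigr)\cap\Bigl(\sum_jT'_j\Bigr)=\sum_{i,j}T_i\cap T'_j.
\]
Let $x=\sum x_i$, with $x_i\in T_i$, lie in the left side. By Proposition
\ref{distr}, $x_r$ lies in $\sum_{i<r}T_r\cap T_i+\sum_jT_r\cap T'_j$. So modulo
the right side we may assume that $x\in\sum_{i<r}T_i$, and the claim follows by
induction. Thus the finite sums of groups of thin functions form a distributive
lattice.

For $U_0,\dots,U_t$ in this lattice let $K(U_0;U_1,\dots,U_t)$ be the complex with
$\bigoplus_{|A|=q}\cM/(U_0+\sum_{i\in A}U_i)$ in degree $q\geq0$. We show by
induction on $t$ that its cohomology is concentrated in degree $0$. The terms
with $t\in A$ form a subcomplex, which is $K(U_0+U_t;U_1,\dots,U_{t-1})$ shifted by
one. The quotient is $K(U_0;U_1,\dots,U_{t-1})$. Up to sign, the connecting map is
the natural map
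\[
\bigcap_{1\leq i<t}(U_0+U_i)\Big/U_0\longrightarrow
\bigcap_{1\leq i<t}(U_0+U_t+U_i)\Big/(U_0+U_t),
\]
and this is surjective by distributivity. Now take $U_0=0$ and
$U_i=\cT_{\cP_i}$.
\end{proof}

\section{Arithmetic subgroups of $\SO^0(d,1)$}\label{secarith}

Let $\Gamma$ and $M$ be as in Theorem \ref{Thrm1}. In this section $\fn$ runs
through an enumeration of all non-zero ideals of $\cO$, and we put
$\Omega=\Gamma/\Gamma(\fn)$ and $N=|\Omega|$. Constants do not depend on $\fn$.

Suppose that $\gamma\in\Gamma(\fn)$, $\gamma\neq1$, moves a point of $\bH^d$ by at
most $r$. After conjugation in $\Gamma$ this point lies in a fixed compact set.
Then the entries of $\gamma$ are $O(e^r)$ at the chosen real place and bounded at
the others. Some entry of $\gamma-1$ is a non-zero element of $\fn$, so
$|\cO/\fn|=O(e^r)$. Moreover $N\leq|\cO/\fn|^{(d+1)^2}$. Hence $N\to\infty$, and
for large $N$ the injectivity radius of $\Gamma(\fn)\bs\bH^d$ is at least a
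constant multiple of $\log N$.

We call a set $A\subset\cO^{d+1}$ definite if it is linearly independent and $Q$
is positive definite on its span. Let $A$ be definite with $|A|\leq d-2$, and let
$\Gamma_A$ be its pointwise stabilizer in $\Gamma$. This is an arithmetic subgroup
of $\SO(A^\perp)$. It acts freely and cocompactly on a totally geodesic subspace
$\bH^{d-|A|}$. Put $\Gamma_A(\fn)=\Gamma_A\cap\Gamma(\fn)$. The following estimate
is standard and goes back to Sarnak and Xue \cite{SX}.

\begin{lem}\label{betti}
If $2i\neq d-|A|$, then
$\rk H^i(\Gamma_A(\fn),M)=O\left([\Gamma_A:\Gamma_A(\fn)]/\log N\right)$.
\end{lem}
\begin{proof}
Put $d'=d-|A|$ and $Y=\Gamma_A(\fn)\bs\bH^{d'}$. The injectivity radius $r$ of $Y$
is at least that of $\Gamma(\fn)\bs\bH^d$. As a $\Gamma_A$-module, $M\otimes\C$ is
a sum of modules $\tau\otimes\pi$, where $\tau$ is an irreducible representation
of $\SO^0(d',1)$ and $\pi$ is unitary. Give the flat bundle an admissible metric
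and let $\Delta$ be the Laplacian on $i$-forms with values in it.

Let $\mu$ be the spectral measure per unit volume of the lift of $\Delta$ to
$\bH^{d'}$. By Kuga's formula \cite[Chapter II]{BW} and the Plancherel theorem,
$\mu$ is a finite sum of point masses and of images of measures $p(\nu)\,d\nu$
under maps $\nu\mapsto\nu^2+c$. Here $c\geq0$, and $p$ is continuous and of
polynomial growth. Since $2i\neq d'$, there are no non-zero square integrable
harmonic $i$-forms on $\bH^{d'}$ \cite{Bo}. So $\mu$ has no mass at $0$.

Let $\varphi\geq0$ be an even Schwartz function with $\varphi(0)=1$, whose Fourier
transform is supported in $[-1,1]$. By finite propagation speed,
\[
\dim\ker\Delta\leq\Tr\varphi(r\sqrt\Delta)=
\vol(Y)\int\varphi(r\sqrt\lambda)\,d\mu(\lambda)=O(\vol(Y)/r).\qedhere
\]
\end{proof}

We now apply section \ref{secthin} to the sets $\Omega$. The group $\Gamma$ acts
on $\cM$ by $(\gamma f)(g)=f(\gamma^{-1}g)$, and $\cT_0$ is a submodule. For
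$v\in\cO^{d+1}$ let $\cP_v$ be the partition of $\Omega$ by the value of
$g^{-1}v\bmod\fn$, and put $\cT_v=\cT_{\cP_v}$. Then $\gamma\cT_v=\cT_{\gamma v}$,
and the stabilizer of $v$ preserves each block of $\cP_v$. For a finite set $A$ of
vectors put $\cM_A=\cM/\sum_{v\in A}\cT_v$.

\begin{lem}\label{atoms}
If $A$ spans $F^{d+1}$, then the blocks of $\bigvee_{v\in A}\cP_v$ have bounded
size.
\end{lem}
\begin{proof}
Choose an integer $t\geq1$ with $t\cO^{d+1}\subset\sum_{v\in A}\cO v$. If $g$ and
$g'$ lie in the same block, then $t(g^{-1}-g'^{-1})\equiv0\bmod\fn$. The group
$(\cO/\fn)[t]$ has at most $t^{[F:\Q]}$ elements.
\end{proof}

\begin{prop}\label{acyclic}
Let $A$ be definite, with $1\leq|A|\leq d-2$. If $2i<d-|A|$, then
$H^i(\Gamma_A,M\otimes\cM_A)=0$.
\end{prop}
\begin{proof}
Fix a finite free resolution of $\Z$ over $\Z[\Gamma_A]$, and a basis of $M$. A
cochain with values in $M\otimes\cM$ is then a finite tuple of elements of $\cM$,
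which we call its coordinates. For each $l$ and $\fn$ the cochain complex is
$\bigoplus_OC^*_O\otimes\Lambda$. Here $O$ runs through the orbits of $\Gamma_A$ on
$\Omega$, and $C^*_O$ is a based complex of free $\Z$-modules of rank $O(|O|)$
which computes $H^*(\Gamma_A(\fn),M)$. The rows and columns of its differential
$\delta$ have bounded $\ell^1$-norm. Let $r$ and $r'$ be the ranks of $\delta$ on
$C^i_O$ and $C^{i-1}_O$. Choose coordinate projections
$\pi\colon C^{i+1}_O\to\Z^r$ and $\pi'\colon C^i_O\to\Z^{r'}$ which are injective on
the images of $\delta$.

A class in $H^i(\Gamma_A,M\otimes\cM_A)$ is represented by a cochain $f$ with
$\delta f=\sum_{v\in A}g_v$, where $g_v$ has coordinates in $\cT_v$. On each $O$
choose a non-singular $r\times r$ submatrix of $\pi\delta$. Since $\Lambda$ is
divisible, we can solve $\pi\delta f_v=\pi g_v$ with $f_v$ supported on the
corresponding $r$ basis elements. By Lemma \ref{height}(2) we have
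$h(f_v|_O\mid g_v|_O)=O(|O|)$, and Proposition \ref{split} gives
$c_7(f_v|_O;g_v|_O)=O(|O|)$. The blocks of $\cP_v$ are unions of orbits $O$. By
Lemmas \ref{cost} and \ref{basic}(1), $f_v$ has coordinates in $\cT_v$.

Put $f'=f-\sum_vf_v$, so that $\pi\delta f'=0$. Solve $\pi'\delta u=\pi'f'$ and put
$f''=f'-\delta u$. Then $f''|_O$ is annihilated by the $r+r'$ rows of $\pi\delta$
and $\pi'$. These rows are independent, because $\pi'$ has rank $r'$ on the kernel
of $\pi\delta$. Moreover $\rk C^i_O-r-r'=\rk H^i(\Gamma_A(\fn),M)$, which is
$O(|O|/\log N)$ by Lemma \ref{betti}. So Lemma \ref{height}(2) gives
$h(f''|_O)=O(|O|)$. Thus $f''$ has coordinates in $\cT_v$ for any $v\in A$. Since
$f=\delta u+f''+\sum_vf_v$, the class is zero.
\end{proof}

Next we choose hyperplanes which are in general position near each point.

\begin{lem}\label{planes}
There are a contractible simplicial complex $\cK$, on which $\Gamma$ acts freely
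and cocompactly, and finite sets $\cA(x)\subset\cO^{d+1}$ indexed by its vertices,
with $\cA(\gamma x)=\gamma\cA(x)$, such that the following holds.
\begin{enumerate}
\item Every subset of $\cA(x)$ with at most $d$ elements is definite.
\item For every simplex $\sigma$, the set $\cA(\sigma)=\bigcap_{x\in\sigma}\cA(x)$
spans $F^{d+1}$.
\item The function $Q$ is injective on $\cA(x)$.
\end{enumerate}
\end{lem}
\begin{proof}
Let $0<\rho<1$, with $4\rho$ less than the injectivity radius of $X$. Let
$Z\subset\bH^d$ be the preimage of a maximal $\rho$-separated subset of $X$. Let
$\cK$ be the nerve of the covering of $\bH^d$ by the open balls of radius $\rho$
with centres in $Z$. The balls are convex, so $\cK$ is contractible.

We use the hyperboloid model, in which $T_y\bH^d=y^\perp$. We attach $d+1$ unit
vectors in $y^\perp$ to each $y\in Z$, one $\Gamma$-orbit of vectors at a time.
When a vector at $y$ is chosen, the number of earlier vectors attached to points
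within $4\rho$ of $y$ is bounded in terms of $d$. Hence there is $\theta>0$,
depending only on $d$, such that the new vector can be taken at distance at least
$\theta$ from the span of the orthogonal projections to $y^\perp$ of any $d-1$ or
fewer of them.

Consider $t\leq d$ of the vectors attached to points within $2\rho$ of some
$x\in Z$, listed in the order in which they were chosen. Let $D_i$ be the Gram
determinant of the first $i$ of them. Projecting to the tangent space at the base
point of the $i$-th vector changes their inner products by $O(\rho)$. Thus
$D_i\geq\theta^2D_{i-1}-O(\rho)$, with constants depending only on $d$. We fix
$\rho$ so small that all $D_i$ are positive.

Modulo $\Gamma$ these are finitely many open conditions. So we can perturb the
vectors equivariantly in such a way that those attached to each $y$ form a basis
of $F^{d+1}$. Multiplying the orbits by suitable positive integers, we arrange that
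all vectors lie in $\cO^{d+1}$ and that $Q$ takes different values on different
orbits. Let $\cA(x)$ be the set of vectors attached to the points within $2\rho$
of $x$. These points are inequivalent under $\Gamma$, which gives (3). We have
shown (1). Finally, $\cA(\sigma)$ contains the basis attached to any vertex of
$\sigma$.
\end{proof}

\begin{prop}\label{onto}
If $2j+1<d$, then the map
$H^j(\Gamma,M\otimes\cT_0)\to H^j(\Gamma,M\otimes\cM)$ is surjective.
\end{prop}
\begin{proof}
For a $\Gamma$-module $U$ put $C^p(U)=\Hom_\Gamma(C_p(\cK),M\otimes U)$. This
complex computes $H^*(\Gamma,M\otimes U)$. Let $\cB_q$ be the collection of all sets
of $q+1$ vectors which are contained in some $\cA(x)$. We order each of them by
the values of $Q$. The order is $\Gamma$-invariant, so the stabilizer of
$A\in\cB_q$ fixes $A$ pointwise. The modules
\[
B^q=\prod_{A\in\cB_q}\cM_A
\]
form a complex under the \v{C}ech differential, with an augmentation
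$\cM\to B^0$. Put $D^{p,q}=C^p(B^q)$.

Let $0\leq q\leq j$ and $A\in\cB_q$. Then $A$ is definite, $|A|\leq d-2$, and
$2(j-q)<d-|A|$. By Shapiro's lemma and Proposition \ref{acyclic},
\[
H^{j-q}(\Gamma,M\otimes B^q)=\prod_{A\in\Gamma\bs\cB_q}
H^{j-q}(\Gamma_A,M\otimes\cM_A)=0.
\]
Therefore $H^j(\Tot D)=0$.

An element of $D^{p,q}$ is an equivariant function of pairs $(\sigma,A)$. The
condition $A\subset\cA(\sigma)$ is inherited by the faces of $\sigma$ and of $A$.
So restriction to the pairs which satisfy it defines a quotient double complex
$\bar D$. For fixed $p$, the complex $\bar D^{p,*}$ is a finite sum over
representatives $\sigma$ of the orbits of $p$-simplices. The summand of $\sigma$ is
the tensor product of $M$ with the \v{C}ech complex of the groups $\cM_A$,
$\emptyset\neq A\subset\cA(\sigma)$. By Corollary \ref{cech} and Lemmas
\ref{planes}(2), \ref{atoms} and \ref{basic}(3), it is a resolution of
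$M\otimes\cM/\cT_0$. Hence $C^*(\cM/\cT_0)\to\Tot\bar D$ is a quasi-isomorphism.

The composite $C^*(\cM)\to C^*(\cM/\cT_0)\to\Tot\bar D$ factors through $\Tot D$.
So the map $H^j(\Gamma,M\otimes\cM)\to H^j(\Gamma,M\otimes\cM/\cT_0)$ is zero, and
the long exact sequence gives the assertion.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Thrm1}]
The group $H^0(\Gamma(\fn),M)$ is torsion free. By Poincar\'e duality and the
universal coefficient theorem,
$H^i(\Gamma(\fn),M)_{\tors}\cong H^{d+1-i}(\Gamma(\fn),M^*)_{\tors}$, where
$M^*=\Hom(M,\Z)$. So it suffices to treat the groups
$T=H^{j+1}(\Gamma(\fn),M)_{\tors}$ with $j\geq0$ and $2j+1<d$.

Let $(C_*,\partial)$ be the $\Z$-dual of the complex $C^*(\Map(\Omega,\Z))$. Then
$T$ is isomorphic to the torsion subgroup of $C_j/\partial C_{j+1}$, and we
identify the two. The module $C_j$ has a basis $\{\omega\}$ indexed by a fixed
number of copies of $\Omega$, and the rows and columns of $\partial$ have bounded
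$\ell^1$-norm. By Lemma \ref{gabber} there is a constant $C$ such that every
element of $T$ is represented by a cycle $\sum n_\omega\omega$ with
$|n_\omega|\leq C$.

For each $\fn$ choose an embedding $x\colon C_j/\partial C_{j+1}\to\Lambda$. Taken
for all $\fn$, and independently of $l$, these form a cocycle in $C^j(\cM)$. By
Proposition \ref{onto} it is cohomologous to a cocycle $y$ with coordinates in
$\cT_0$. Thus for each $l$ and all large $N$ we have a homomorphism
$y\colon C_j\to\Lambda$ which agrees with $x$ on cycles, and a family $e$, such that
\[
h(e)\leq\varepsilon_lN,\qquad\sum_\omega c_a(y(\omega);e)\leq C_lN.
\]
Since $a$ does not depend on $l$, we can fix $l$ with
$(a+3)\varepsilon_l\leq\varepsilon/2$. Then we fix an integer $K\geq2$ with
$C_l\log(2C+1)/\log K\leq\varepsilon/2$, and put $P=K!$.

Let $E$ be the set of $\omega$ with $c_a(y(\omega);e)>\log K$. It has at most
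$C_lN/\log K$ elements. Let $\omega\notin E$ and $N>K$. Then the lattice
$R\subset\Z$ which realizes $c_a(y(\omega);e)$ is non-zero and has index at most
$K$, so it contains $P$. Hence $Py(\omega)=e(u_\omega)$ for an integer vector
$u_\omega$ with $|u_\omega|\leq PN^a$. If $t\in T$ is represented as above, then
\[
x(Pt)=P\sum_{\omega\in E}n_\omega y(\omega)+
e\Bigl(\sum_{\omega\notin E}n_\omega u_\omega\Bigr).
\]
The first term takes at most $(2C+1)^{|E|}$ values. For large $N$ the argument of
$e$ has norm at most $N^{a+2}$. By Lemma \ref{height}(3) the second term then takes
at most $\exp((a+3)\varepsilon_lN)$ values. As $x$ is injective, we obtain
$\log|PT|\leq\varepsilon N$ for all but finitely many $\fn$. Finally we multiply
$P$ by the orders of the groups $T$ for the remaining ideals.
\end{proof}

\section{Towers of congruence subgroups}\label{sectower}

We return to a sequence $(\fn_k)$ as in the introduction. For a finite abelian
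group $T$ one has
\begin{equation}\label{factor}
|T|=|PT|\cdot|T[P]|.
\end{equation}
Note also that Theorem \ref{Thrm1} remains true when $P$ is replaced by a
multiple.

\begin{proof}[Proof of Corollary \ref{Cor1}]
Put $T_k=H^j(\Gamma_k,M)_{\tors}$. Let $\varepsilon>0$ and let $P$ be as in Theorem
\ref{Thrm1}. If $(\fn_k)$ is cofinal, then $P$ divides the norm of $\fn_k$ for large
$k$. The part of $T_k$ prime to this norm is then contained in $PT_k$, which proves
(1). For (2) write $P=\prod p^{e_p}$. By \eqref{factor},
\[
\log|T_k|\leq\varepsilon N_k+\sum_{p\mid P}e_p\log p\cdot\dim_{\F_p}T_k[p].
\]
This shows that the condition is sufficient, and it is clearly necessary.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Thrm2}]
The numbers $\mu_{j,k}$ are bounded by Lemma \ref{gabber}. Fix $P\geq1$ and put
\[
a_j(M)=\log|H^j(\Gamma_k,M)[P]|,\qquad b_j(M)=\rk H^j(\Gamma_k,M).
\]
The exact sequence $0\to M\to M\to M/PM\to0$ gives
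\[
\log|H^j(\Gamma_k,M/PM)|=a_j(M)+a_{j+1}(M)+b_j(M)\log P.
\]
In a basis of $M$, the entries of the operator $\gamma-1$ are rational polynomials
without constant term in the integer coordinates of the matrix $\gamma-1$ over
$\cO$. Since $(\fn_k)$ is cofinal, $\Gamma_k$ acts trivially on $M/PM$ for large
$k$. The left side is then $\rk M\cdot\log|H^j(\Gamma_k,\Z/P\Z)|$. Furthermore
$b_j(M)=b_j(\Z)\rk M+o(N_k)$. For $2j\neq d$ this follows from Lemma \ref{betti}
with $A=\emptyset$, and for $2j=d$ it then follows from the Euler characteristic.
As $a_0(M)=a_0(\Z)=0$, induction on $j$ gives
\begin{equation}\label{small}
a_j(M)=a_j(\Z)\rk M+o(N_k)\quad\text{for all }j.
\end{equation}

Now let $j\neq(d+1)/2$ and $\varepsilon>0$. Choose $P$ such that Theorem
\ref{Thrm1} holds for both $M$ and $\Z$. By \eqref{factor} and \eqref{small},
\[
\limsup_{k\to\infty}\left|N_k^{-1}\log|H^j(\Gamma_k,M)_{\tors}|-\mu_{j,k}\rk M\right|
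\leq\varepsilon(1+\rk M).
\]
This proves \eqref{offmid}.

Let $d=2n+1$ and let $M$ be strongly acyclic. The injectivity radius of
$\Gamma_k\bs\bH^d$ tends to infinity. So \cite[Lemma 4.1, Theorem 4.5]{BV}, together
with the equality of analytic and Reidemeister torsion \cite{Mu}, gives
\[
\lim_{k\to\infty}N_k^{-1}\sum_j(-1)^{j+1}\log|H^j(\Gamma_k,M)|=\log T^{(2)}_X(M).
\]
Inserting \eqref{offmid} for $j\neq n+1$, we obtain \eqref{mid}.
\end{proof}

Corollary \ref{Cor2} follows from Theorem \ref{Thrm2} and \eqref{L2asymp}, because
the bound for $\mu_{j,k}$ does not depend on $m$.

\begin{bmrk}\label{sharp}
Let $d=2n+1$, let $M_m$ be as in Corollary \ref{Cor2}, and let $(\fn_k)$ be cofinal.
By \eqref{L2asymp}, \eqref{mid}, \eqref{factor} and \eqref{small} there is a constant
$C$, independent of $m$ and $P$, such that
\[
\liminf_{k\to\infty}N_k^{-1}\log\left|P\cdot H^{n+1}(\Gamma_k,M_m)\right|\geq
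(c_n\vol(X)\,m-C)\rk M_m .
\]
So for large $m$ the conclusion of Theorem \ref{Thrm1} fails in degree $n+1$.
\end{bmrk}

\begin{thebibliography}{ABFG}

\bibitem[ABFG]{ABFG} M. Ab\'ert, N. Bergeron, M. Fr\k{a}czyk, D. Gaboriau,
\emph{On homology torsion growth}, J. Eur. Math. Soc. \textbf{27} (2025).

\bibitem[AGN]{AGN} M. Ab\'ert, T. Gelander, N. Nikolov, \emph{Rank, combinatorial
cost, and homology torsion growth in higher rank lattices}, Duke Math. J.
\textbf{166} (2017), 2925--2964.

\bibitem[AOS]{AOS} G. Avramidi, B. Okun, K. Schreve, \emph{Homology growth,
hyperbolization, and fibering}, Geom. Funct. Anal. \textbf{34} (2024), 303--376.

\bibitem[Ba]{Ba} W. Banaszczyk, \emph{New bounds in some transference theorems in
the geometry of numbers}, Math. Ann. \textbf{296} (1993), 625--635.

\bibitem[BC]{BC} N. Bergeron, L. Clozel, \emph{Quelques cons\'equences des travaux
d'Arthur pour la topologie des vari\'et\'es hyperboliques}, Invent. Math.
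\textbf{192} (2013), 505--532.

\bibitem[BV]{BV} N. Bergeron, A. Venkatesh, \emph{The asymptotic growth of torsion
homology for arithmetic groups}, J. Inst. Math. Jussieu \textbf{12} (2013),
391--447.

\bibitem[Bo]{Bo} A. Borel, \emph{The $L^2$-cohomology of negatively curved
Riemannian symmetric spaces}, Ann. Acad. Sci. Fenn. Ser. A I Math. \textbf{10}
(1985), 95--105.

\bibitem[BW]{BW} A. Borel, N. Wallach, \emph{Continuous cohomology, discrete
subgroups, and representations of reductive groups}, second edition, Amer. Math.
Soc., 2000.

\bibitem[Ch]{Ch} J. G. Chen, \emph{The $\F_p$-Singer conjecture for hyperbolic
manifolds}, arXiv:2612.35185.

\bibitem[ES]{ES} B. Efron, C. Stein, \emph{The jackknife estimate of variance},
Ann. Statist. \textbf{9} (1981), 586--596.

\bibitem[Gr]{Gr} D. Grayson, \emph{Reduction theory using semistability}, Comment.
Math. Helv. \textbf{59} (1984), 600--634.

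\bibitem[Le]{Le} T. T. Q. L\^e, \emph{Growth of homology torsion in finite coverings
and hyperbolic volume}, Ann. Inst. Fourier \textbf{68} (2018), 611--645.

\bibitem[MaM]{MaM} S. Marshall, W. M\"uller, \emph{On the torsion in the cohomology
of arithmetic hyperbolic 3-manifolds}, Duke Math. J. \textbf{162} (2013), 863--888.

\bibitem[Mo]{Mo} A. Montanari, \emph{Estimating random variables from random sparse
observations}, European Trans. Telecomm. \textbf{19} (2008), 385--403.

\bibitem[Mu]{Mu} W. M\"uller, \emph{Analytic torsion and $R$-torsion for unimodular
representations}, J. Amer. Math. Soc. \textbf{6} (1993), 721--753.

\bibitem[MP]{MP} W. M\"uller, J. Pfaff, \emph{On the growth of torsion in the
cohomology of arithmetic groups}, Math. Ann. \textbf{359} (2014), 537--555;
arXiv:1302.0742.

\bibitem[SX]{SX} P. Sarnak, X. Xue, \emph{Bounds for multiplicities of automorphic
representations}, Duke Math. J. \textbf{64} (1991), 207--227.

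\bibitem[Sl]{Sl} R. Slutsky, \emph{Sparse random covers and growth of torsion in
first homology}, arXiv:2608.05037.

\bibitem[So]{So} C. Soul\'e, \emph{Perfect forms and the Vandiver conjecture},
J. Reine Angew. Math. \textbf{517} (1999), 209--221.

\end{thebibliography}

\end{document}
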